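\documentclass{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\lk}{\operatorname{lk}}

\numberwithin{equation}{subsubsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{fact}[equation]{Fact}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Orbits of automorphisms of special groups]{Return sets and orbit problems for automorphisms of special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a right-angled Artin group or, more generally, a virtually special group with unique roots, and let $H$ be a virtual retract of $G$. We prove a Skolem--Mahler--Lech theorem for the automorphisms $\varphi$ of $G$: the integers $n$ such that $\varphi^n(g)$ lies in $H$, or is conjugate into $H$, form the union of a finite set and of some residue classes modulo an integer that depends only on $G$ and $H$. We also show that the orbits of conjugacy classes under virtually polycyclic subgroups of $\Out(G)$ are detected in finite quotients. As a consequence, the two orbit problems solved by Brinkmann for free groups are decidable for all these groups. The proofs rest on the separation of conjugacy classes by polynomial class functions.
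\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a finitely generated group. We denote by $[g]$ the conjugacy class of $g\in G$, and $g\sim h$ means $[g]=[h]$. A subgroup of $G$ is a \emph{virtual retract} if it is a retract of a subgroup of finite index. The right-angled Artin group of a finite simple graph has one generator $x_v$ for each vertex $v$ and one relation $x_vx_w=x_wx_v$ for each edge $\{v,w\}$.

\subsection{Orbits of automorphisms}
\subsubsection{Brinkmann's problems}
The basic algorithmic questions on the iterates of an automorphism are the following.

\begin{problem}\label{problem}
Given $\varphi\in\Aut(G)$ and $g,h\in G$, decide whether there is $n\in\Z$ such that
$$\mathrm{(B1)}\quad \varphi^n(g)=h;\qquad\qquad \mathrm{(B2)}\quad \varphi^n(g)\sim h.$$
\end{problem}

Problem (B2) is the conjugacy problem in $G\rtimes_\varphi\Z$ for elements of $G$. For other extensions of $G$, the group $\langle\varphi\rangle$ has to be replaced by a subgroup of $\Out(G)$. This is the orbit decidability problem of Bogopolski, Martino and Ventura \cite{BMV}.

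\begin{fact}\label{known}\leavevmode
\begin{enumerate}
\item \cite{KL}: Given a rational square matrix $T$ and rational vectors $u,u'$, one can decide whether $T^nu=u'$ for some $n\geq0$.
\item \cite{Bri}: Problems {\rm(B1)} and {\rm(B2)} are decidable for free groups.
\item \cite{BMV}: There is a finitely generated group of automorphisms of the free group of rank $3$ whose orbit problem on conjugacy classes is undecidable.
\end{enumerate}
\end{fact}

Statement (2) was extended to endomorphisms by Logan \cite{Log} and Carvalho--Delgado \cite{CD}. Its proof uses train tracks, which are not available for right-angled Artin groups. For these groups Day \cite{Day} solved the orbit problem for the full automorphism group, but, as far as we know, Problem \ref{problem} was open. We treat the following larger class.

\begin{definition}
A group is \emph{virtually special} if it has a subgroup of finite index that is a virtual retract of a right-angled Artin group. It is \emph{admissible} if moreover it has unique roots, that is, $x^m=y^m$ with $m\geq1$ implies $x=y$.
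\end{definition}

Right-angled Artin groups are residually torsion-free nilpotent \cite{DK}, so they are admissible. The same holds for fundamental groups of compact special cube complexes \cite{HW} and for torsion-free cocompactly cubulated hyperbolic groups \cite{Agol}. Admissible groups are finitely presented, and their subgroups of finite index are admissible.

\subsubsection{Return sets}
In the generalized Brinkmann problems of Carvalho \cite{Car}, the target $h$ is replaced by a subset, for instance a subgroup $H$. For $G=\Z^r$, the shape of the set of solutions $n$ is given by the Skolem--Mahler--Lech theorem. Our first result says that the shape is the same for every admissible group, with a period that is uniform in the automorphism and in the starting point.

\begin{theorem}\label{SML}
Let $G$ be an admissible group and $H$ a virtual retract of $G$. There is an integer $d=d(G,H)\geq1$ such that, for all $\varphi,\psi\in\Aut(G)$ and $g,h\in G$, each of the following sets is the union of a finite set and of some residue classes modulo $d$:
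\begin{enumerate}
\item $\{n\in\Z:\varphi^n(g)\in H\}$;
\item $\{n\in\Z:\varphi^n(g)\text{ is conjugate to an element of }H\}$;
\item $\{n\in\Z:\varphi^n(g)\sim\psi^n(h)\}$.
\end{enumerate}
\end{theorem}

All finitely generated subgroups of free groups and of surface groups are virtual retracts, as are the convex-cocompact subgroups of compact special groups \cite{HW}. Some assumption on $H$ is necessary; see Section \ref{sharp}.

\subsubsection{A local-global principle and decidability}
If $N\subseteq G$ is a characteristic subgroup, then $\Out(G)$ acts on the conjugacy classes of $G/N$.

\begin{theorem}\label{localglobal}
Let $G$ be an admissible group, $S\subseteq\Out(G)$ a virtually polycyclic subgroup and $g,h\in G$. Assume that, for every characteristic subgroup $N$ of finite index, the conjugacy classes of $g$ and $h$ in $G/N$ lie in the same $S$-orbit. Then $[h]\in S\cdot[g]$.
\end{theorem}

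For $S=1$ this contains Minasyan's theorem \cite{Min} that right-angled Artin groups are hereditarily conjugacy separable, which we do not use. We then obtain a solution of Problem \ref{problem}.

\begin{theorem}\label{decidable}
Let $G$ be an admissible group.
\begin{enumerate}
\item There is an algorithm which, given $g,h\in G$ and finitely many automorphisms generating a virtually polycyclic subgroup $S$ of $\Out(G)$, decides whether $[h]\in S\cdot[g]$.
\item There is an algorithm which, given $g,h\in G$ and an endomorphism $\varphi$ of $G$, decides whether $\varphi^n(g)=h$ for some $n\geq0$.
\end{enumerate}
In particular {\rm(B1)} and {\rm(B2)} are decidable for $G$.
\end{theorem}

\begin{remark}
We do not make the finite sets in Theorem \ref{SML} effective. Already for $G=\Z^r$ this is a form of the open Skolem problem, which asks whether a given rational linear recurrence has a zero. In Section \ref{oracle} we show that an algorithm for the Skolem problem would decide whether the sets (1) and (2) are empty.
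\end{remark}

\subsection{Polynomial functions}
The three theorems are deduced from two statements about finite-dimensional quotients of the group algebra of $G$.

\subsubsection{Definitions}
Let $K\subseteq G$ be a normal subgroup of finite index. Write $J_K$ for the kernel of $\Q[G]\rightarrow\Q[G/K]$ and, for $c\geq1$, set
$$M_c:=\Q[G]/J_K^c.$$

\begin{definition}
A function $G\rightarrow\Q$ is \emph{$K$-polynomial} if its linear extension to $\Q[G]$ factors through some $M_c$.
\end{definition}

If $K$ is characteristic, let $\Pi_K$ be the group of automorphisms of $G$ acting trivially on $G/K$ and on $H_1(K,\Z/3)$. It is a normal subgroup of finite index of $\Aut(G)$.

\subsubsection{Results}
The dimension of $M_c$ grows with $c$, but one congruence condition controls all the $M_c$ at once.

\begin{proposition}\label{level}
Let $K$ be a characteristic subgroup of finite index of a finitely generated group $G$ and let $\varphi\in\Pi_K$.
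\begin{enumerate}
\item In a $\varphi$-equivariant quotient of some $M_c$, every $\varphi$-periodic vector is fixed.
\item For every $K$-polynomial function $f$ and every $g\in G$, the function $n\mapsto f(\varphi^n(g))$ on $\Z$ is identically zero or has finitely many zeros.
\end{enumerate}
\end{proposition}

To apply this to conjugacy classes we need enough polynomial class functions. It is essential that they are all polynomial with respect to the same subgroup $K$.

\begin{proposition}\label{separation}
Let $G$ be a virtually special group. There is a subgroup $K$ of finite index, stable under every endomorphism of $G$, such that:
\begin{enumerate}
\item two elements of $K$ on which all $K$-polynomial class functions of $G$ agree are conjugate in $G$;
\item the $K$-polynomial functions separate the elements of $G$.
\end{enumerate}
\end{proposition}

\subsection{Strategy}
The graded pieces of $M_c$ are built from tensor powers of $H_1(K,\Q)$. Proposition \ref{level} therefore follows from Minkowski's lemma on congruences modulo $3$ and from the classical Skolem--Mahler--Lech theorem. Controlling all tensor powers by a single congruence condition is a known technique for Galois representations; see for instance \cite[Section 2.1.1]{Amb}.

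Proposition \ref{separation} has two steps. The first is to show that the conjugacy classes of a right-angled Artin group have linearly independent traces in the Magnus expansion. The expansion is a variant of the one in \cite{DK}, and for free groups such traces appear in the work of Kawazumi and Kuno \cite{KK}. The second is to map suitable subgroups of finite index to other right-angled Artin groups without identifying conjugacy classes. For this we combine the labelling by hyperplanes of Haglund and Wise \cite{HW} with Minasyan's finite quotients compatible with retractions \cite{Min}.

Theorem \ref{SML} follows by expressing each return set as the common zero set of a family of linear recurrences. A related result is Bell's theorem \cite{Bell} on automorphisms of affine varieties, which applies to Zariski closed conditions on one representation variety. Here conjugacy is tested in infinitely many modules, so the uniformity of the period is needed. For Theorem \ref{localglobal}, we show that the stabilizers in $S$ of the traces of a power of $g$ in the $M_c$ form an eventually constant chain. This reduces the statement to the conjugacy separability of virtually polycyclic groups.

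\subsection{Organization of the paper}
Section \ref{polynomial} contains the proofs of Propositions \ref{level} and \ref{separation}. The theorems are proved in Section \ref{proofs}, which closes with remarks on periodic conjugacy classes, on effectivity and on the assumption on $H$.

\subsection{Conventions and notation}
The augmentation ideal of $\Q[K]$ is denoted by $I_K$. In a finitely generated group, the intersection of the subgroups of index at most $e$ has finite index and is stable under all endomorphisms. Hence every subgroup of finite index contains one with these two properties. If $A$ is a right-angled Artin group and $W$ a set of vertices, $A_W$ is the subgroup generated by the $x_v$ with $v\in W$, and $\rho_W:A\rightarrow A_W$ is the retraction killing the other generators. The set of neighbours of $v$ is $\lk(v)$. In algorithmic statements $G$ is fixed, elements are given as words, and endomorphisms are given by the images of the generators.

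\section{Polynomial functions}\label{polynomial}
\subsection{Proof of Proposition \ref{level}}
\subsubsection{The modules $M_c$}\label{modules}
Let $K$ be normal of finite index in a finitely generated group $G$. One has
\begin{equation}\label{decomposition}
J_K^c=\bigoplus_t I_K^c\,t,
\end{equation}
where $t$ runs over representatives of $G/K$. The map
\begin{equation}\label{graded}
H_1(K,\Q)^{\otimes i}\otimes\Q[G/K]\longrightarrow J_K^i/J_K^{i+1}
\end{equation}
sending $k_1\otimes\dots\otimes k_i\otimes Kt$ to $(k_1-1)\cdots(k_i-1)t$ is well defined and surjective. It commutes with every endomorphism of $G$ that preserves $K$. So $M_c$ has finite dimension. The same argument over $\Z$ shows that the image $\Lambda_c$ of $\Z[G]$ in $M_c$ is a finitely generated abelian group.

If $G$ is finitely presented, then so is $K$, and $\Q[K]/I_K^c$ is the quotient of a truncated free algebra by the ideal defined by the relators. By (\ref{decomposition}) one can then compute $M_c$, the map $G\rightarrow M_c$, and the action on $M_c$ of any endomorphism preserving $K$.

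We record three formal properties.
\begin{itemize}
\item Translates of $K$-polynomial functions are $K$-polynomial, since $J_K^c$ is a two-sided ideal.
\item If a function on $K$ vanishes on $I_K^c$, its extension by zero to $G$ is $K$-polynomial, by (\ref{decomposition}).
\item If $f$ is $K$-polynomial and $\alpha:G'\rightarrow G$ is a homomorphism with $\alpha(K')\subseteq K$, where $K'$ is normal of finite index in $G'$, then $f\circ\alpha$ is $K'$-polynomial.
\end{itemize}

\subsubsection{End of the proof}
We use the Skolem--Mahler--Lech theorem in the following form.

\begin{fact}[\cite{Lech}]\label{lech}
Let $u_1,\dots,u_r$, with $r\geq1$, be nonzero algebraic numbers such that no $u_i/u_j$ with $i\neq j$ is a root of unity. If $P_1,\dots,P_r\in\overline\Q[T]$ are nonzero, then $\sum_iP_i(n)u_i^n$ vanishes for only finitely many $n\in\Z$.
\end{fact}

Let $U$ be the group of algebraic units congruent to $1$ modulo $3$. It is torsion free: if $\zeta$ is a root of unity of prime order $p$, then $(1-\zeta)/3$ has norm $p/3^{p-1}\notin\Z$.

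Let $\varphi\in\Pi_K$. It acts on $H_1(K,\Z)$ modulo torsion by an invertible matrix congruent to the identity modulo $3$. So its eigenvalues on $H_1(K,\Q)$ lie in $U$, and by (\ref{graded}) so do its eigenvalues on every $M_c$.

On the span of the orbit of a periodic vector, $\varphi$ has finite order and its eigenvalues lie in $U$. Hence it is the identity there, which gives (1). For (2), the Jordan decomposition of $\varphi$ on a suitable $M_c$ gives $f(\varphi^n(g))=\sum_iP_i(n)u_i^n$ for all $n\in\Z$, with distinct $u_i\in U$. Unless all the $P_i$ vanish, Fact \ref{lech} applies.\qed

\subsection{Proof of Proposition \ref{separation}}
\subsubsection{Preliminaries}
Let $A$ be a right-angled Artin group. A \emph{letter} is an element $x_v^{\pm1}$ and a \emph{syllable} is an element $x_v^a$ with $a\neq0$. On words in letters, on words in syllables and on sequences of vertices we consider two \emph{moves}: the exchange of two consecutive terms whose vertices are joined by an edge, and cyclic rotation. The conjugacy classes of $A$ are described as follows.

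\begin{fact}\label{conjugacy}\leavevmode
\begin{enumerate}
\item \cite{Ser}: Two words having the least possible number of letters among the words representing elements of a given conjugacy class differ by moves.
\item \cite{Green}, \cite[Section 3]{Fer}: The same holds for words in syllables. Moreover, a word in syllables is minimal in this sense if and only if no sequence of moves makes two syllables with the same vertex consecutive.
\end{enumerate}
\end{fact}

We prove two claims and assemble them in Section \ref{assemble}.

\medskip\noindent
\textbf{Claim 1:} There is a family $\Theta=(\theta_C)_C$ of class functions $A\rightarrow\Q$, each vanishing on some power of $I_A$, such that the vectors $\Theta(g)$ attached to pairwise non-conjugate elements $g$ are linearly independent.

\medskip\noindent
\textbf{Claim 2:} Every subgroup of finite index of $A$ contains a normal subgroup $A_1$ of $A$ of finite index for which there are a right-angled Artin group $A'$ and a homomorphism $j:A_1\rightarrow A'$ that is injective on conjugacy classes.

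\subsubsection{Proof of Claim 1}
Let $A^+\subseteq A$ be the monoid generated by the $x_v$. It is graded by the sum of the exponents and is finite in each degree. Let $R$ be the degree completion of $\Q[A^+]$. The rule $x_v\mapsto\exp(x_v)$ defines a homomorphism $\mu:A\rightarrow R^\times$.

For a conjugacy class $C$ of $A$, the elements of $C\cap A^+$ all have the same degree. Let $\tau_C:R\rightarrow\Q$ be the sum of the coefficients of these finitely many elements, and set $\theta_C:=\tau_C\circ\mu$. Since $yz\sim zy$ for $y,z\in A^+$, one has $\tau_C(rr')=\tau_C(r'r)$ for $r,r'\in R$. So $\theta_C$ is a class function. Since $\mu(I_A^c)$ has no term of degree less than $c$, the function $\theta_C$ vanishes on a power of $I_A$.

For $\underline v=(v_1,\dots,v_k)$ and $a\in\Z^k$, write $x_{\underline v}^a:=x_{v_1}^{a_1}\cdots x_{v_k}^{a_k}$. In multi-index notation,
\begin{equation}\label{expansion}
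\mu(x_{\underline v}^a)=\sum_{b\in\Z_{\geq0}^k}\frac{a^b}{b!}\,x_{\underline v}^b.
\end{equation}

Suppose that $\sum_i\lambda_i\Theta(g_i)=0$ is a nonempty relation, with $\lambda_i\neq0$ and the $g_i$ pairwise non-conjugate. Represent each class $[g_i]$ by a minimal word in syllables. Let $k$ be the largest number of syllables of these words and $\underline v$ the sequence of vertices of one of length $k$. Since $\Theta(1)\neq0$, one has $k\geq1$. Let $E$ be the set of indices $i$ whose sequence of vertices differs from $\underline v$ by moves. For $i\in E$ we may assume that $g_i=x_{\underline v}^{a(i)}$, with $a(i)\in(\Z\setminus\{0\})^k$.

The sequences of moves taking $\underline v$ to itself induce a group $\Sigma$ of permutations of $\{1,\dots,k\}$. By Fact \ref{conjugacy}(2), all the words $x_{\underline v}^a$ with $a\in(\Z\setminus\{0\})^k$ are minimal, and two of them are conjugate if and only if their exponents lie in the same $\Sigma$-orbit. In particular the $a(i)$ lie in distinct orbits.

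Let $e\in\Z_{>0}^k$ and $C:=[x_{\underline v}^e]$. A word with fewer than $k$ syllables does not represent an element of $C$. Neither does a word with $k$ syllables whose vertices cannot be brought to $\underline v$ by moves. So (\ref{expansion}) gives $\theta_C(g_i)=0$ for $i\notin E$ and
$$\theta_C(g_i)=\frac1{e!}\sum_{b\in\Sigma\cdot e}a(i)^b\qquad\text{for }i\in E.$$
As $e$ varies, the polynomials $\sum_{b\in\Sigma\cdot e}T^b$ span $T_1\cdots T_k\,\Q[T_1,\dots,T_k]^\Sigma$. Hence
$$\sum_{i\in E}\lambda_i\,a(i)_1\cdots a(i)_k\,P(a(i))=0$$
for every $\Sigma$-invariant polynomial $P$. Such a polynomial can take arbitrary rational values on finitely many distinct orbits. So $\lambda_i=0$ for $i\in E$, a contradiction.\qed

\subsubsection{Proof of Claim 2}
Choose a normal subgroup $B$ of $A$ of finite index contained in the given subgroup, and set
$$A_1:=\bigcap_W\rho_W^{-1}(B),\qquad Q:=A/A_1,$$
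where $W$ runs over all sets of vertices. Then $A_1\subseteq B$. Since $\rho_W\rho_{W'}=\rho_{W\cap W'}$, each $\rho_W$ preserves $A_1$ and induces a retraction of $Q$ onto the image $Q_W$ of $A_W$. An element of $Q_W\cap Q_{W'}$ is fixed by $\rho_W\rho_{W'}$, so
\begin{equation}\label{intersection}
Q_W\cap Q_{W'}=Q_{W\cap W'}.
\end{equation}
We use the same symbol for an element of $A$ and for its image in $Q$.

Let $A'$ be the right-angled Artin group with one generator $y_{v,q}$ for each vertex $v$ and each coset $qQ_{\lk(v)}$, where $y_{v,q}$ and $y_{v',q'}$ are joined by an edge if and only if $v$ and $v'$ are. The rule $y_{v,q}\mapsto x_v$ defines a homomorphism $\pi:A'\rightarrow A$. To $q\in Q$ and a word $w$ in the letters of $A$ we attach a word $\ell(q,w)$ in the letters of $A'$ by
$$\ell(q,x_v):=y_{v,q},\qquad \ell(q,x_v^{-1}):=y_{v,qx_v^{-1}}^{-1},\qquad \ell(q,ww'):=\ell(q,w)\,\ell(qw,w').$$
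If $a,b$ are letters whose vertices are joined by an edge, then $\ell(qa,b)=\ell(q,b)$. So exchanging $a$ and $b$ in $w$ exchanges the corresponding letters of $\ell(q,w)$. Also, $\ell(q,aa^{-1})$ is a cancelling pair for every letter $a$. Hence the element of $A'$ represented by $\ell(q,w)$ depends only on $q$ and on the element of $A$ represented by $w$. It follows that $j(g):=\ell(1,g)$ is a homomorphism on $A_1$.

Write $g\in A_1$ as $twt^{-1}$, with $t\in A$ and $w$ a word of minimal length in the conjugacy class of $g$ in $A$. Then $w$ represents an element of $A_1$, and
$$j(g)=\ell(1,t)\,\ell(t,w)\,\ell(1,t)^{-1}.$$
Since $\pi$ sends letters to letters and $\ell(t,w)$ to $w$, the word $\ell(t,w)$ has minimal length in its conjugacy class. Every move on $\ell(t,w)$ is induced by a change of the pair $(t,w)$ that preserves $twt^{-1}$ and the length of $w$. Indeed, an exchange comes from an exchange in $w$, and a rotation by one letter comes from replacing $(t,aw'')$ by $(ta,w''a)$.

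Now let $g=twt^{-1}$ and $g'=t'w't'^{-1}$ be two elements of $A_1$ written in this way, and assume $j(g)\sim j(g')$. By Fact \ref{conjugacy}(1) and the previous paragraph, we may assume that $\ell(t,w)$ and $\ell(t',w')$ are the same word. Applying $\pi$ gives $w=w'$. If $w$ is empty then $g=g'$, so assume that it is not.

Let $\delta\in Q$ be the image of $t^{-1}t'$, let $a$ be the first letter of $w$ and let $v$ be its vertex. The equality $\ell(t,a)=\ell(t',a)$ says that $\delta$ or $x_v\delta x_v^{-1}$ lies in $Q_{\lk(v)}$, according to the sign of $a$. Since $x_v$ centralizes $Q_{\lk(v)}$, in both cases $\delta\in Q_{\lk(v)}$ and $(ta)^{-1}(t'a)=\delta$. Going through the letters of $w$ in order, we find that $\delta\in Q_{\lk(v)}$ for every vertex $v$ of $w$.

By (\ref{intersection}), $\delta$ lifts to an element $z\in A_W$, where $W$ is the intersection of these sets $\lk(v)$. Then $z$ commutes with $w$, and $t'=utz$ for some $u\in A_1$. Therefore $g'=ugu^{-1}$.\qed

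\subsubsection{End of the proof}\label{assemble}
Let $G_0\subseteq G$ be a subgroup of finite index that is a retract of a subgroup $A_0$ of finite index of a right-angled Artin group $A$. Let $A_1\subseteq A_0$ and $j:A_1\rightarrow A'$ be given by Claim 2, and let $\Theta$ be given by Claim 1 for $A'$. Choose $K\subseteq G_0\cap A_1$ of finite index in $G$ and stable under all endomorphisms of $G$. For $g\in K$ set
$$F(g):=\sum_{s\in G/K}\ \sum_{t\in A_0/A_1}\Theta\bigl(j(t(sgs^{-1})t^{-1})\bigr),$$
and set $F(g):=0$ for $g\in G\setminus K$.

Changing the representatives $s$ and $t$ conjugates the argument of $j$ by an element of $A_1$. So $F$ is well defined. It is a class function of $G$, because conjugating $g$ permutes the cosets $s$. Each summand is the composition of $\Theta$ with a homomorphism $K\rightarrow A'$, so the coordinates of $F$ are $K$-polynomial by Section \ref{modules}.

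Assume that $g,h\in K$ satisfy $F(g)=F(h)$. By linear independence, $j(h)$ is conjugate to $j(t(sgs^{-1})t^{-1})$ for some $s$ and $t$. By Claim 2, $h$ and $sgs^{-1}$ are conjugate in $A_0$. Applying the retraction $A_0\rightarrow G_0$, they are conjugate in $G_0$. This proves (1).

For (2), let $g\neq h$ in $G$. If $gh^{-1}\notin K$, they have different images in $M_1=\Q[G/K]$. Otherwise (1) gives a $K$-polynomial function $f$ with $f(gh^{-1})\neq f(1)$, and a translate of $f$ separates $g$ from $h$.\qed

\section{Proofs of the theorems}\label{proofs}
\subsection{Proof of Theorem \ref{SML}}
\subsubsection{Pairs of homomorphisms}
Call a subset of $\Z$ \emph{$d$-regular} if its intersection with each residue class modulo $d$ is either finite or the whole class.

\begin{lemma}\label{pairs}
Let $\alpha,\beta:G'\rightarrow G$ be homomorphisms from a finitely generated group to an admissible group. There is $d\geq1$ such that, for all $\varphi\in\Aut(G')$ and $g\in G'$, the sets
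$$\{n\in\Z:\alpha(\varphi^n(g))=\beta(\varphi^n(g))\},\qquad\{n\in\Z:\alpha(\varphi^n(g))\sim\beta(\varphi^n(g))\}$$
are $d$-regular.
\end{lemma}

\begin{proof}
Let $K\subseteq G$ be as in Proposition \ref{separation}. Choose a characteristic subgroup $K'$ of $G'$ of finite index contained in $\alpha^{-1}(K)\cap\beta^{-1}(K)$, and set $d:=[\Aut(G'):\Pi_{K'}]$. Since $G$ has unique roots, neither set changes if $g$ is replaced by a positive power. So we may assume $g\in K'$.

By Proposition \ref{separation}, an integer $a+dn$ lies in the first (resp. second) set if and only if
\begin{equation}\label{recurrence}
(f\circ\alpha-f\circ\beta)\bigl(\varphi^{dn}(\varphi^a(g))\bigr)=0
\end{equation}
for every $K$-polynomial function (resp. $K$-polynomial class function) $f$. The function $f\circ\alpha-f\circ\beta$ is $K'$-polynomial and $\varphi^d\in\Pi_{K'}$. By Proposition \ref{level}(2), for fixed $a$ and $f$ the set of solutions $n$ of (\ref{recurrence}) is finite or equal to $\Z$. The same is then true of the intersection of these sets over all $f$.
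\end{proof}

\subsubsection{End of the proof}\label{endSML}
A $d$-regular set is $d'$-regular for every multiple $d'$ of $d$, so we may treat the three sets separately. For (3), apply Lemma \ref{pairs} to the two projections $G\times G\rightarrow G$, the automorphism $\varphi\times\psi$ and the element $(g,h)$.

For (1) and (2), let $r:G_0\rightarrow H$ be a retraction, with $G_0$ of finite index in $G$. Choose a characteristic subgroup $N$ of $G$ of finite index contained in $G_0$, and set $d_0:=|\Aut(G/N)|$. Let $d_1$ be given by Lemma \ref{pairs} for the homomorphisms $\mathrm{id},r:G_0\rightarrow G_0$. We show that the two sets are $d_0d_1$-regular. Replacing $(\varphi,g)$ by $(\varphi^{d_0},\varphi^a(g))$ for $0\leq a<d_0$, it is enough to prove that they are $d_1$-regular when $\varphi$ acts trivially on $G/N$. In this case $\varphi(G_0)=G_0$.

If $g\notin G_0$, the set (1) is empty. If $g\in G_0$, it is defined by $\varphi^n(g)=r(\varphi^n(g))$, so it is $d_1$-regular.

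Let $t$ run over representatives of $G/N$. For every $n$, the elements $\varphi^n(t)$ are again representatives. So $\varphi^n(g)$ is conjugate into $H$ in $G$ if and only if, for some $t$ with $tgt^{-1}\in G_0$, the element $\varphi^n(tgt^{-1})$ is conjugate into $H$ in $G_0$. An element $y\in G_0$ is conjugate into $H$ in $G_0$ if and only if it is conjugate to $r(y)$ in $G_0$. Indeed, $y=uzu^{-1}$ with $u\in G_0$ and $z\in H$ gives $r(y)=r(u)zr(u)^{-1}$. Hence the set (2) is a finite union of $d_1$-regular sets, and so it is $d_1$-regular.\qed

\subsection{Proof of Theorem \ref{localglobal}}
\subsubsection{Traces}\label{traces}
Let $K$ be as in Proposition \ref{separation} and set $m:=[G:K]$. Let $V_c$ be the quotient of $M_c$ by the linear span of the elements $yz-zy$, and let $L_c\subseteq V_c$ be the image of $\Lambda_c$. The group $\Out(G)$ acts on $V_c$ and preserves the finitely generated abelian group $L_c$. Write $v_c(g)\in L_c$ for the image of $g^m$. It depends only on $[g]$, and it is compatible with the action of $\Out(G)$ and with the projections $V_{c+1}\rightarrow V_c$.

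The $K$-polynomial class functions are the linear forms on the spaces $V_c$. Since $g^m,h^m\in K$ and $G$ has unique roots, Proposition \ref{separation}(1) gives
\begin{equation}\label{detect}
g\sim h\quad\Longleftrightarrow\quad v_c(g)=v_c(h)\text{ for every }c\geq1.
\end{equation}

\subsubsection{Stabilizers}
Let $T_c\subseteq S$ be the stabilizer of $v_c(g)$, so that $T_{c+1}\subseteq T_c$.

\begin{lemma}\label{chain}
The sequence $(T_c)_c$ is eventually constant.
\end{lemma}

\begin{proof}
Let $S'$ be the intersection of $S$ with the image of $\Pi_K$, and set $T'_c:=T_c\cap S'$. If $T'_{c+1}$ has finite index in $T'_c$, then $v_{c+1}(g)$ is periodic under every element of $T'_c$. By Proposition \ref{level}(1), this forces $T'_{c+1}=T'_c$. So every strict inclusion in the sequence $(T'_c)_c$ lowers the Hirsch length, and this sequence is eventually constant. Since $[T_c:T'_c]\leq[S:S']<\infty$, so is $(T_c)_c$.
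\end{proof}

\subsubsection{End of the proof}
We need the theorem of Remeslennikov and Formanek.

\begin{fact}[\cite{Rem}, \cite{For}]\label{polycyclic}
Two elements of a virtually polycyclic group that are conjugate in all its finite quotients are conjugate.
\end{fact}

Fix $c\geq1$. For $e\geq1$, the kernel $N$ of $G\rightarrow(\Lambda_c/e\Lambda_c)^\times$ is characteristic of finite index. By assumption, there are $u\in G$ and an automorphism $\varphi$ with class in $S$ such that $\varphi(g)\equiv uhu^{-1}$ modulo $N$. Then $\varphi(g)^m-uh^mu^{-1}$ maps into $e\Lambda_c$, so that
$$\varphi\cdot v_c(g)\equiv v_c(h)\pmod{eL_c}.$$
Every finite quotient of the virtually polycyclic group $L_c\rtimes S$ factors through some $(L_c/eL_c)\rtimes S$. By Fact \ref{polycyclic}, $v_c(g)$ and $v_c(h)$ are conjugate in $L_c\rtimes S$. As $L_c$ is abelian, this means that
$$X_c:=\{s\in S:s\cdot v_c(g)=v_c(h)\}$$
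is not empty.

The sets $X_c$ decrease with $c$, and $X_c$ is a coset of $T_c$. By Lemma \ref{chain} they are eventually constant, so they have a common element $s$. By (\ref{detect}), $s\cdot[g]=[h]$.\qed

\subsection{Proof of Theorem \ref{decidable}}
\subsubsection{Proof of (1)}
Run two searches in parallel. The first lists the words $\varphi$ in the given automorphisms and their inverses, the elements $u\in G$ and the consequences of the relators of $G$. It stops if it finds an equality $\varphi(g)=uhu^{-1}$.

The second computes, for $e=1,2,\dots$, the quotient of $G$ by the intersection of its subgroups of index at most $e$, together with the action of $S$ on the conjugacy classes of this quotient. It stops if the classes of $g$ and $h$ lie in different orbits. By Theorem \ref{localglobal}, exactly one of the two searches stops.\qed

\subsubsection{Kernels of iterates}
For (2) we need an effective form of a standard Noetherianity argument.

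\begin{lemma}\label{kernel}
Given an endomorphism $\varphi$ of $G$, one can compute $n_0$ such that $\ker(\varphi^n)\subseteq\ker(\varphi^{n_0})$ for all $n\geq0$.
\end{lemma}

\begin{proof}
Right-angled Artin groups are linear over $\Z$ \cite{HsW}. By induction from a subgroup of finite index, $G$ has a faithful representation $\rho:G\rightarrow GL_r(\Q)$. Let $\mathcal O$ be the coordinate ring of the affine $\Q$-scheme $\operatorname{Hom}(G,GL_r)$, and let $\sigma:G\rightarrow GL_r(\mathcal O)$ be the universal representation. There is an explicit endomorphism $\Phi$ of $\mathcal O$ such that $\Phi(\sigma(y))=\sigma(\varphi(y))$ for all $y\in G$.

The ideals $\ker(\Phi^n)$ increase and can be computed by elimination. So one can find $n_0$ with $\ker(\Phi^{n_0})=\ker(\Phi^{n_0+1})$, and the sequence is constant from $n_0$ on. If $\varphi^n(y)=1$, the entries of $\sigma(y)-1$ are killed by $\Phi^n$, hence by $\Phi^{n_0}$. Specializing $\sigma$ to $\rho$ gives $\varphi^{n_0}(y)=1$.
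\end{proof}

\subsubsection{Proof of (2)}
Let $K$ be as in Proposition \ref{separation}, so that $\varphi$ acts on each $M_c$. By (\ref{graded}), the eigenvalues of $\varphi$ on all the $M_c$ lie in a single number field. Let $d$ be the number of roots of unity in this field. Then every $\varphi$-periodic vector of every $M_c$ is fixed by $\varphi^d$. So, by Proposition \ref{separation}(2), if the image of $h$ is periodic in every $M_c$, then $\varphi^d(h)=h$.

Periodicity in $M_c$ is decidable by Fact \ref{known}(1), and the word problem of $G$ is solvable because $G$ embeds in some $GL_r(\Q)$. Hence a search produces one of the following.

\begin{itemize}
\item \emph{An integer $c$ such that the image of $h$ in $M_c$ is not periodic.} Then $\varphi^n(g)$ and $h$ have the same image in $M_c$ for at most one $n\geq0$. By Fact \ref{known}(1) we decide whether this $n$ exists. If it does, we find it and test the equality $\varphi^n(g)=h$ in $G$.

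\item \emph{An integer $e\geq1$ such that $\varphi^e(h)=h$.} If $\varphi^n(g)=h$ for some $n$, then $g^{-1}\varphi^e(g)\in\ker(\varphi^n)$. Lemma \ref{kernel} then gives $\varphi^{n_0+e}(g)=\varphi^{n_0}(g)$. So it is enough to test the exponents $n<n_0+e$.\qed
\end{itemize}

\subsection{Further remarks}
\subsubsection{Periodic conjugacy classes}
Let $G$ be admissible and keep the notation of Section \ref{traces}. If $[g]$ is periodic under $\varphi\in\Pi_K$, then every $v_c(g)$ is periodic, hence fixed by Proposition \ref{level}(1). By (\ref{detect}), $[g]$ is fixed. So $\Out(G)$ has a subgroup of finite index whose elements fix all their periodic conjugacy classes. Statements of this kind are due to Ivanov for mapping class groups \cite{Iva}, to Handel and Mosher for free groups \cite{HM}, and to Guerch for toral relatively hyperbolic groups \cite{Gue}.

\subsubsection{Reduction to the Skolem problem}\label{oracle}
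Fix $G$ and $H$, and assume that one can decide whether a rational linear recurrence has a zero. Then one can decide whether the sets (1) and (2) of Theorem \ref{SML} are empty.

By Section \ref{endSML}, it is enough to treat the intersection of a residue class $a+d\Z$ with one of the sets of Lemma \ref{pairs}, for the pair $\mathrm{id},r:G_0\rightarrow G_0$. Membership of a given integer can be tested by Theorem \ref{decidable}(1) for $G_0$ with $S=1$. If $a$ belongs to the set, we are done. If not, a search through the modules $M_c$ finds a function $f$ for which (\ref{recurrence}) fails at $n=0$. The left-hand side of (\ref{recurrence}) is then an explicit linear recurrence, in $n$ and in $-n$, with finitely many zeros. Applying the assumed algorithm to its successive shifts lists these zeros, and we test each of them.

\subsubsection{Arbitrary finitely generated subgroups}\label{sharp}
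Theorem \ref{SML} fails for general finitely generated subgroups $H$ of right-angled Artin groups: every recursively enumerable set $E\subseteq\Z$ occurs as a set of type (1). To see this, consider
$$B:=\langle a,b,c\mid[a^nba^{-n},c]=1\text{ for }n\in E\rangle.$$
It is the semidirect product by $\Z$ of the graph group on generators $b_i,c_j$ ($i,j\in\Z$), in which $b_i$ and $c_j$ commute exactly when $i-j\in E$. So $[a^nba^{-n},c]=1$ in $B$ if and only if $n\in E$.

By Higman's embedding theorem, $B$ embeds in a finitely presented group $P$. Write $P$ as a quotient of a free group $F$ with a finite basis containing $a,b,c$. By Mihailova's construction, the fibre product $H:=F\times_PF$ is a finitely generated subgroup of $G:=F\times F$. Let $\varphi$ send the generator $b$ of the first factor to $aba^{-1}$ and fix all the other generators. Then $\varphi^n(([b,c],1))\in H$ if and only if $n\in E$.

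\end{document}
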